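\documentclass[11pt, letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\runin}[1]{\vspace{3mm}\noindent{\bf\boldmath #1}}
\def\C{\mathcal{C}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\T{\mathcal{T}}
\def\U{\mathcal{U}}
\def\Z{\mathcal{Z}}

\title{Deterministic Bounds on Local Sorting and Set Maxima}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An unknown total order on $n$ elements can be examined only through comparisons. In {\em local sorting} we are given $m$ pairs of elements and must order each pair. In {\em set maxima} we are given $m$ subsets and must find the largest element of each. In 1993, Goddard, Kenyon, King and Schulman solved both problems with an optimal expected number $O(n\log(2+m/n))$ of comparisons. To our knowledge, no general deterministic method has improved on the two trivial ones: sort everything, or handle every pair or set separately.

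We settle the deterministic comparison complexity of local sorting: $O(n\log(2+m/n))$ comparisons suffice in the worst case.

For set maxima, we obtain the same optimal bound when $m\le n/\log^4 n$, and when $m/n$ is at least a fixed iterated logarithm of $n$. In between we lose at most a factor $O(\log^* n)$. In particular, the maxima of $n$ arbitrary sets can be found deterministically with $O(n\log^* n)$ comparisons, in place of $O(n\log n)$. All bounds count comparisons only.
\end{abstract}

\section{Introduction}

Many algorithms need only a small part of the information that sorting would provide. Random sampling is the usual way to avoid paying for the rest: one sorts a sparse sample and uses its elements as pivots. A deterministic algorithm has no such option, because an adversary can declare whichever elements were sampled to be the smallest.

This paper studies two basic problems of this kind. In both, $n$ distinct elements carry an unknown total order, any two of them may be compared, and the {\em cost} of an algorithm is its worst-case number of comparisons.
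\begin{itemize}
\item[$-$] {\bf (Local Sorting)} Given a graph with $m$ edges on the elements, determine the larger endpoint of every edge.
\item[$-$] {\bf (Set Maxima)} Given $m$ sets of elements, determine the largest element of every set.
\end{itemize}
The graph or set system is known in advance, and computation between comparisons is free. In other words, we ask for the depth of a comparison tree.

\subsection{Previous Results}

Logarithms have base 2, and $\log^{(c)}$ denotes the $c$-fold iterated logarithm.

\runin{Counting Bounds.} Set maxima goes back to Graham, Yao and Yao \cite{gyy}. An argument of Fredman reported there shows that $n$ sets have only $2^{O(n)}$ possible answers. Counting therefore gives no superlinear lower bound, and it has been asked ever since whether $O(n)$ comparisons suffice.

\runin{Randomized Algorithms.} Goddard, Kenyon, King and Schulman \cite{gkks} solved both problems with $O(n\log(2+m/n))$ comparisons in expectation, and proved matching lower bounds. Pettie and Ramachandran \cite{pr} reduced the number of random bits exponentially, but did not remove them.

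\runin{Deterministic Algorithms.} Better bounds than sorting are known for special set systems. Koml\'os \cite{komlos} handled paths in a tree, which is the case needed to verify minimum spanning trees. Bar-Noy, Motwani and Naor \cite{bmn} handled random set systems and projective geometries, and Liberatore \cite{lib} handled systems arising from certain matroids. We know of no deterministic $o(n\log n)$ bound for $n$ arbitrary sets. For local sorting, we know of no general bound below $\min\{m,n\log n\}$.

\subsection{Our Results}

\runin{On Graphs: An Optimal Bound.} We show that local sorting can be done deterministically at cost $O(n\log(2+m/n))$ (Theorem~\ref{thm:ls}). This is optimal for all $m\ge n$, while for $m<n$ one simply compares every pair. Randomization thus saves at most a constant factor in the worst case.

\runin{On Set Systems: Moving Below $n\log n$.} We prove two deterministic bounds for set maxima (Theorems~\ref{thm:few} and~\ref{thm:sm}):
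\[
O\big(n+m\log^4(n+m)\big)\qquad\text{and}\qquad O\big(n\log(2+m/n)\cdot\log^* n\big).
\]
The first is linear for $m\le n/\log^4 n$. The factor $\log^* n$ in the second disappears when $m\ge n\log^{(c)}n$ for a constant $c$. This determines the complexity in both ranges. We fall short of a linear bound for $m=n$, where the answer now lies between $\Omega(n)$ and $O(n\log^* n)$.

\runin{Techniques.} Our algorithms resemble the way Tao and Wang \cite{tw} build summaries for range counting with relative error. They work in rounds, at geometrically decreasing scales. Each round discards the ranges that are settled, and samples only from the region on which the surviving ranges disagree. Our rounds work on an order that we cannot see. In Section~\ref{sec:ls}, each round samples only from the comparisons that are still undetermined, and settles a constant fraction of them. In Section~\ref{sec:few}, each element tracks a shrinking family of its sets at geometric scales, and samples from that family.

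The new difficulty is the adversary. We overcome it by sampling {\em sets} in place of elements. Whether a sample of sets is good depends on the order only through a short description, called a fingerprint. A fingerprint is a small net or approximation in the sense of \cite{hw,lls}, together with its local order. The algorithm never learns the true fingerprint, but there are few enough of them to guard against all at once.

Several ingredients are borrowed. Sorting a sparse set of pivots within a larger radius comes from \cite{gkks}. Charging searches to a count of the remaining possibilities is due to Fredman \cite{fredman}. Union bounds over short descriptions go back to Kleitman and Winston \cite{kw}, and Kane, Lovett and Moran \cite{klm} used a sample that is good for all inputs to derandomize decision trees. Our weights on fingerprints are a pessimistic estimator \cite{rag}.

\section{Fingerprints}\label{sec:pre}

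\noindent{\bf Existing Tools.} We use four standard facts.
\begin{enumerate}
\item[F1.] The element of a given rank among $k$ elements can be found, and the others split around it, at cost $O(k)$ \cite{bfprt}.
\item[F2.] Suppose the gaps of a sorted list have probabilities $\pi_i$, and gaps with $\pi_i=0$ cannot occur. There is a search that places a new element at cost at most $2+\log(1/\pi_i)$ when it lies in gap $i$ \cite{gm,fredman}.
\item[F3.] Let $X$ be a sum of $k$ indicators. If each equals 1 with probability at least $p$ given the earlier ones, then $\Pr[X<pk/2]\le e^{-pk/8}$. If they are independent, then $\Pr[X\ge a]\le 2^{-a}$ for all $a\ge 6\,\mathbf{E}X$.
\item[F4.] A graph with $k$ vertices and maximum degree $d$ has at most $(d+1)^k$ acyclic orientations. (The out-degrees determine the orientation, as one sees by repeatedly removing a sink.)
\end{enumerate}

\runin{A New Definition.} Let $\Gamma$ be a graph on the elements. A {\em fingerprint of size $x$} on $\Gamma$ is a set $R$ of at most $x$ elements, together with an acyclic orientation of the induced graph $\Gamma[R]$. It is {\em true} if the orientation agrees with the input order.

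\begin{lemma}\label{lem:count}
Let $\Delta\ge2$ and $1\le x\le n$. If $n/x$ and the maximum degree of $\Gamma$ are both $\Delta^{O(1)}$, there are $2^{O(x\log\Delta)}$ fingerprints of size $x$.
\end{lemma}

\begin{proof}
There are at most $(en/x)^x$ choices of $R$. Now apply F4.
\end{proof}

\section{Optimal Local Sorting}\label{sec:ls}

We prove the following statement, for a suitable constant $C$, by lexicographic induction on the integers $n$ and $\Delta\ge2$:
\begin{equation}\label{eq:ind}
\text{a graph with at most $n$ vertices and $n\Delta$ edges can be locally sorted at cost $Cn\log\Delta$.}
\end{equation}
If $\Delta\ge n$, we sort all the vertices. If $\Delta$ is below a large constant $\Delta_0$, we compare all the edges. So assume $\Delta_0\le\Delta<n$, and set
\[
L=\lceil\log\Delta\rceil,\qquad K=20L^2,\qquad s=\lceil n/K\rceil\le 2n/K .
\]
In this section, constants hidden by $O(\cdot)$ depend on neither $C$ nor $\Delta_0$.

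\subsection{Algorithm}

\subsubsection{Removing High Degrees}

At most $2n/\Delta$ vertices have degree above $\Delta^2$; call them {\em heavy}. Join two heavy vertices if they are adjacent or have a common neighbor that is not heavy. This graph has at most $2n\Delta^4$ edges, and we sort it recursively. Every other vertex then performs a binary search among its heavy neighbors.

This settles all edges at heavy vertices. Let $G$ be the remaining graph, whose degrees are at most $\Delta^2$. Write $G^j$ for the graph joining vertices at distance at most $j$ in $G$.

\subsubsection{The Rounds}

An edge of $G$ is {\em open} if its direction does not follow from the comparisons made so far. While the number $E$ of open edges exceeds $nK$, we perform a round:
\begin{enumerate}
\item For each vertex $v$, divide its neighbors along open edges into disjoint {\em blocks} of size $K$, leaving out fewer than $K$ of them. Call $v$ the {\em center} of these blocks.
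\item Choose a sequence of $s$ blocks, called the {\em sample}, as described in Section~\ref{sec:choose}.
\item In each sampled block, find the elements of ranks $K/4$ and $3K/4$. Let $P$ be the set of these {\em pivots}.
\item Sort $G^8[P]$ recursively.
\item Locate each vertex among the pivots within distance 4 of it. These were sorted in Step 4.
\end{enumerate}
For the searches in Step 5, consider the orientations of $G^8$ induced by the total orders that agree with all comparisons so far. Each of them puts the vertex in one gap. We use F2, with $\pi_i$ the fraction that put it in gap $i$.

Once $E\le nK$, we sort the graph of open edges recursively.

\subsubsection{Choosing the Sample}\label{sec:choose}

Let $M$ be the number of blocks in the current round; blocks with different centers count as different. Then $MK\ge 2E-nK>E$. Put
\[
d=MK/n>K,\qquad q=\lceil d/80\rceil\le d/40 .
\]

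Let $\F$ be the set of fingerprints of size $10rn/K$ on $G^4$, where $r$ is a constant fixed below. By Lemma~\ref{lem:count}, $\log|\F|=O(sL)$.

A fingerprint $f$ with vertex set $R$ sorts $R\cap S$ for every block $S$. If $R\cap S\neq\emptyset$, the four {\em marks} of $S$ are the elements of $R\cap S$ of ranks $\lceil\alpha|R\cap S|\rceil$, for $\alpha=0.15,\,0.35,\,0.65,\,0.85$. The {\em hull} of $S$ is the closed interval between its outer marks, and its {\em core} is the closed interval between its inner marks.

For blocks that have marks, say that $S'$ {\em covers} $S$ if
\begin{itemize}
\item[$-$] $S$ and $S'$ share a vertex, and their cores intersect; and
\item[$-$] the hull of $S$ is not contained in the interior of the hull of $S'$.
\end{itemize}
Marks of intersecting blocks are within distance 4 in $G$, so this relation depends only on $f$. Call $f$ {\em rich} in this round if, for every family $\U$ of at least $M/2$ blocks, there are at least $M/80$ blocks that each cover at least $q$ members of $\U$.

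Given $f$, go through the sample in order. If the current block covers at least $q$ unclaimed blocks, it {\em claims} the first $q$ of them (in a fixed enumeration) and is called {\em productive}. The sample {\em cheats} $f$ if $f$ is rich but fewer than $s/160$ of the sampled blocks are productive.

Give $f$ the weight $\exp(s\,c_f/1280)$, where $c_f$ is the number of rounds so far in which $f$ was cheated. We choose a sample that at most doubles the total weight of $\F$. Making this choice requires no comparisons.

\subsection{Analysis}

\subsubsection{The Number of Rounds}

\begin{lemma}\label{lem:cheat}
A sample that at most doubles the total weight always exists. After $\rho$ rounds, every $f\in\F$ has been cheated at most $\rho/10+O(L)$ times.
\end{lemma}

\begin{proof}
Draw the $s$ blocks independently and uniformly. At most $sq\le M/20$ blocks are ever claimed. So if $f$ is rich, each draw is productive with probability at least $1/80$, given the earlier draws. By F3, $f$ is cheated with probability at most $e^{-s/640}$. Its expected weight therefore grows by a factor of at most $1+e^{-s/640}e^{s/1280}\le2$, which proves the first statement.

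After $\rho$ rounds, $\exp(s\,c_f/1280)\le2^\rho|\F|$. The second statement follows because $\log|\F|=O(sL)$, and because $s\ge\Delta/K\ge10^4$ when $\Delta_0$ is large.
\end{proof}

Now fix the input order. A true fingerprint {\em represents} a block if the ranks of its four marks within the block lie, respectively, in
\[
(0.1K,\,0.2K],\qquad(0.3K,\,0.4K],\qquad(0.6K,\,0.7K],\qquad(0.8K,\,0.9K].
\]
Suppose $R$ contains each vertex independently with probability $r/K$. Applying Chebyshev's inequality to each tenth of a block shows that the block is represented with probability tending to 1 as $r\to\infty$, uniformly in $K\ge r$. We fix $r$ so that this probability is at least $1-10^{-8}$.

\begin{lemma}\label{lem:rich}
A true fingerprint that represents at least $3M/4$ blocks is rich.
\end{lemma}

\begin{proof}
See Appendix~\ref{app:rich}.
\end{proof}

\begin{lemma}\label{lem:progress}
Suppose a true fingerprint $f$ represents all but a fraction $10^{-5}$ of the blocks, and all but a fraction $10^{-5}$ of the sample. If $f$ is not cheated, the round closes at least $E/400000$ open edges.
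\end{lemma}

\begin{proof}
By Lemma~\ref{lem:rich}, $f$ is rich. Hence at least $s/160-10^{-5}s\ge s/200$ sampled blocks are both productive and represented. They claim at least $sq/200\ge M/16000$ distinct blocks, of which at least $M/20000$ are represented.

Let $S$ be one of the latter, claimed by a represented block $S'$. The two pivots of $S'$ lie on opposite sides of the core of $S'$, and within its hull. The hull of $S$ meets that core. If it contained neither pivot, it would lie strictly between them, and thus in the interior of the hull of $S'$. This is excluded because $S'$ covers $S$. So the hull of $S$ contains a pivot $p$ of $S'$.

At least $K/10$ elements of $S$ are below $p$, and at least $K/10$ are above it. All of $S$, and its center $v$, are within distance 4 of $p$, so Step 5 determines their relations to $p$. Whether $v\le p$ or $v\ge p$, this closes at least $K/10$ edges between $v$ and $S$.

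An edge is counted at most once from each endpoint. The number of edges closed is therefore at least $MK/400000\ge E/400000$.
\end{proof}

\begin{lemma}\label{lem:rounds}
The algorithm performs $O(L)$ rounds.
\end{lemma}

\begin{proof}
Suppose it performs $\rho$ rounds on the given input. The blocks and samples of these rounds are now fixed. Draw $R$ at random as above, and let $f$ be the true fingerprint on $R$.

By Markov's inequality, each round violates the representation hypothesis of Lemma~\ref{lem:progress} with probability at most $0.002$. Thus, with probability at least $0.98$, at least $0.9\rho$ rounds satisfy it. Also, $|R|\le10rn/K$ with probability at least $0.9$. Fix an $R$ with both properties, so that $f\in\F$.

By Lemmas~\ref{lem:cheat} and~\ref{lem:progress}, at least $0.8\rho-O(L)$ rounds reduce $E$ by a constant factor. As $E$ starts at most $n\Delta$ and exceeds $nK$ before every round, $\rho=O(L)$.
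\end{proof}

\subsubsection{Bounding the Cost}

The binary searches among heavy vertices cost $O(nL)$. Step 3 costs $O(sK)=O(n)$ per round by F1.

For Step 5, note that a search ending in gap $i$ multiplies the number of consistent orientations of $G^8$ by at most $\pi_i$. This number starts at $2^{O(nL)}$ by F4, never increases, and never reaches zero. The terms $\log(1/\pi_i)$ thus sum to $O(nL)$ over the whole run. The additive terms in F2 contribute $2n$ per round. By Lemma~\ref{lem:rounds}, the work outside recursive calls totals $O(nL)$.

The induction hypothesis bounds the recursive calls as follows:
\begin{itemize}
\item[$-$] The call on the heavy vertices costs $O(C(n/\Delta)L)$.
\item[$-$] Each of the $O(L)$ calls in Step 4 has at most $2s\le4n/K$ vertices and degree $\Delta^{O(1)}$. Together they cost $O(C(n/K)L^2)=O(Cn)$.
\item[$-$] The final call costs at most $Cn\log K$, since $K<\Delta$.
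\end{itemize}
If $\Delta_0$ is large, these sum to at most $\frac12Cn\log\Delta$. Choosing $C$ large afterwards establishes \eqref{eq:ind}.

\begin{theorem}\label{thm:ls}
Every graph with $n$ vertices and $m$ edges can be locally sorted deterministically with $O(n\log(2+m/n))$ comparisons.
\end{theorem}

\section{A Linear Bound for Few Sets}\label{sec:few}

We turn to set maxima. The {\em degree} of an element is the number of sets containing it. From now on, $\Delta$ is the largest among $2$, the set sizes and the degrees, and $L=\lceil\log\Delta\rceil$.

Two elements are {\em within distance $j$} if a chain of at most $j$ sets, each meeting the next, leads from one to the other. For constant $j$, Theorem~\ref{thm:ls} lets us order all pairs within distance $j$ in any set $P$ of elements at cost $O(|P|L)$.

An element can be discarded once it is known to lie below a member of each set containing it. One comparison per element would essentially suffice if we knew which of its sets has the smallest maximum. The procedure below, called a {\em sweep}, guesses such a set for a constant fraction of the elements. We state it in the generality needed in Section~\ref{sec:general}.

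\subsection{Algorithm}

A sweep receives a set $Y$ of elements, a family $\T$ of at most $\mu$ of the sets, and integers $t,g\ge1$. Every $y\in Y$ must belong to at least $t$ members of $\T$. There are $B=64L^2$ rounds, grouped into $16L$ {\em epochs} of $4L$ rounds each. Every $y\in Y$ holds a {\em ticket} $(b(y),\omega(y))\in\{1,\dots,B\}\times(0,1]$, chosen in advance.

After round $b$, each $T\in\T$ has a {\em leader} $r_b(T)\in T\cup\{-\infty\}$, with $r_0(T)=-\infty$. Its {\em key} at time $b$ is the triple consisting of $r_b(T)$, the index of $T$, and $b$. Keys are compared lexicographically. Leaders never decrease, so the key of a set increases with time.

For each $y$, list the members of $\T$ containing $y$ in increasing order of their keys at time $b$. Let $A_b^y(j)$ consist of the first $j$ sets of this list, or the whole list if it is shorter. Say that $j$ is {\em steady} for $y$ in round $b$ if at least half of $A^y_{b-1}(j)$ belongs to $A^y_b(2j)$.

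Each $y$ keeps a {\em scale} $j(y)$, which is reset to $t$ at the start of every epoch. Round $b$ runs as follows:
\begin{enumerate}
\item Every $y$ with $b(y)=b$ {\em joins} the set at position $\lceil\omega(y)j(y)\rceil$ of its list at time $b-1$.
\item If at least $g$ elements join $T$, find the $g$-th largest of them, and let $r_b(T)$ be the larger of this element and $r_{b-1}(T)$. Otherwise, $r_b(T)=r_{b-1}(T)$.
\item The $g-1$ largest elements that joined $T$ are {\em lost} (all of them, if fewer than $g$ joined). Every other $y$ that joined $T$ receives the {\em bound} $u(y)=r_b(T)\ge y$.
\item Order the leaders of all intersecting pairs of sets. This determines the new lists.
\item For every $y\in Y$ whose scale was not steady in this round, double $j(y)$.
\end{enumerate}
A scale that is at least half the length of the list is always steady. So $j(y)$ never exceeds that length, and Step 1 is well defined.

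Finally, order all pairs $r_b(T),r_{b'}(T')$ with $T\cap T'\neq\emptyset$. Call $y$ {\em certified} if it has a bound $u(y)$, and fewer than $t$ of the sets $T\in\T$ containing $y$ have $r_B(T)<u(y)$. The last sort reveals which elements are certified.

\subsection{Analysis}

\subsubsection{Correctness}

A {\em history} specifies the relative order of the keys of $T$ and $T'$, at any two times, whenever $T\cap T'\ne\emptyset$. We consider only acyclic histories in which the key of each set increases with time. By F4, there are $2^{O(\mu BL)}=2^{O(\mu L^3)}$ of them. A history determines all lists and all scales, without reference to the tickets.

Fix a history and an element $y$, and drop the superscript $y$. Let $\theta$ be the $t$-th smallest key in the list of $y$ at time $B$. A ticket is {\em winning} if it makes $y$ join, in some round $b$, a set whose key at time $b$ is at most $\theta$. In the actual history, an element with a winning ticket is either lost or certified: its bound is at most the final leader of every set at position $t$ or later.

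\begin{lemma}\label{lem:win}
For every history and every $y$, a uniformly random ticket is winning with probability at least $1/4$.
\end{lemma}

\begin{proof}
Let $a_b$ be the number of sets in the list of $y$ whose key at time $b$ is at most $\theta$. These sets form $A_b(a_b)$, and they shrink with time:
\[
A_b(a_b)\subseteq A_{b-1}(a_{b-1}),\qquad \Delta\ge a_0\ge\dots\ge a_B=t .
\]
Call an epoch {\em quiet} if $a_b$ drops by a factor of at most $5/4$ during it. At most $\log_{5/4}\Delta<4L$ epochs are not quiet.

Consider a quiet epoch, and let $a$ be the value of $a_b$ at its end. Let $j^*$ be the number of the form $2^it$ with $a/2<j^*\le a$. In each round $b$ of the epoch,
\[
A_b(a)\subseteq A_b(a_b)\subseteq A_{b-1}(a_{b-1}).
\]
So $A_b(a)$ omits at most $a_{b-1}-a\le a/4<j^*/2$ members of $A_{b-1}(a_{b-1})$. Since $A_{b-1}(j^*)\subseteq A_{b-1}(a_{b-1})$, more than half of $A_{b-1}(j^*)$ lies in $A_b(a)\subseteq A_b(2j^*)$. Hence $j^*$ is steady throughout the epoch, and the scale of $y$ never exceeds $j^*$.

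The scale doubles at most $L$ times in the epoch, so it is steady in at least $3L$ rounds. Take such a round $b$, with scale $j$. We claim that at least half of $A_{b-1}(j)$ lies in $A_b(a)$. For $j=j^*$ this was just shown. For $j\le j^*/2$ it follows from steadiness, since $2j\le a$.

All sets in $A_b(a)$ have key at most $\theta$ at time $b$. So a ticket for round $b$ wins with probability at least $1/2$ over $\omega(y)$. There are at least $12L\cdot3L\ge B/2$ such rounds in total.
\end{proof}

\begin{lemma}\label{lem:sweep}
There is a constant $c_0$ with the following property. Suppose $|Y|\ge c_0\,g\mu L^3$. Let $\Z$ be a finite collection of maps $Z$, each assigning to every $y\in Y$ a family $Z(y)$ of at most $z$ sets. Then tickets can be chosen so that, for every input order:
\begin{enumerate}
\item[(i)] at least $|Y|/16$ elements are certified;
\item[(ii)] for each $Z\in\Z$, the number of $y$ that join a member of $Z(y)$ is $O(|Y|z/t+\mu L^3+\log(1+|\Z|))$.
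\end{enumerate}
\end{lemma}

\begin{proof}
Draw the tickets independently. For a fixed history, Lemma~\ref{lem:win} and F3 show that fewer than $|Y|/8$ tickets win with probability at most $e^{-|Y|/32}$. If $c_0$ is large, then with probability at least $3/4$ this happens for no history, and in particular not for the actual one. At most $g\mu B\le|Y|/16$ elements are lost, which gives (i).

Now fix a history and a map $Z$. Each $y$ chooses uniformly among at least $t$ sets, so it joins a member of $Z(y)$ with probability at most $z/t$, independently of the other elements. The upper tail in F3, with a union bound over histories and maps, gives (ii) with probability at least $3/4$.
\end{proof}

\subsubsection{Bounding the Cost}

By F1, Step 2 costs $O(|Y|)$ over all rounds. Step 4 costs $O(\mu L)$ per round, and the final sort costs $O(\mu BL)$. Under the hypothesis of Lemma~\ref{lem:sweep}, a sweep therefore costs $O(|Y|)$.

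To solve set maxima, let $\T$ consist of all $m$ sets, let $Y$ be their union, and take $t=g=1$. While $|Y|\ge c_0mL^3$, perform a sweep and delete from $Y$ every certified element that is not a final leader. A certified $y$ satisfies $y\le r_B(T)$ for every $T\ni y$, so no maximum is deleted.

Each sweep deletes at least $|Y|/16-m\ge|Y|/32$ elements, and so all sweeps together cost $O(n)$. We finish by ordering all remaining pairs within distance 1, at cost $O(mL^4)$.

\begin{theorem}\label{thm:few}
The maxima of $m$ sets on $n$ elements can be found deterministically with $O(n+m\log^4\Delta)$ comparisons, where $\Delta\le\max\{2,n,m\}$ bounds the set sizes and degrees.
\end{theorem}

\section{Set Maxima for Arbitrary Families}\label{sec:general}

With many sets, we cannot afford a leader for each. We will sweep over a sample of the sets, and show that the resulting bounds $u(y)$ are useful for almost all the others.

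Throughout the recursion below, $n$ and $m$ stay fixed as upper bounds on the numbers of elements and sets. Put
\[
D=2+m/n,\qquad\lambda=\max\{L,\lceil D\rceil\},
\]
so that $m\le\lambda n$. If $\Delta\le\lambda^{100}$, or if $\lambda$ is below a large constant, then $\log\Delta=O(\log D)$. In that case we order all pairs within distance 1 at cost $O(n\log D)$, and stop.

Otherwise $n\ge\Delta/\lambda\ge\lambda^{99}$. We use the following parameters, which we have not tried to optimize:
\[
p=\lambda^{-16},\quad g=\lambda^{10},\quad k=\lambda^{23},\quad z=\lambda^{40},\quad t=\lambda^{56},\quad w=\lambda^{73},\quad h=\lambda^{77},
\]
\[
\mu=2p\lambda n,\qquad N=n/\lambda^4,\qquad q=\lceil N/w\rceil .
\]
Note that $N\le qw\le2N$.

\subsection{Algorithm}

\subsubsection{Choosing the Sample}

Let $\F$ be the set of fingerprints of size $2n\lambda/k$ on the graph that joins elements within distance 2. By Lemma~\ref{lem:count}, $\log|\F|=O(n\lambda^{-21})$.

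For $f\in\F$ with element set $R$, let $v_f(S)$ be the largest element of $R\cap S$ according to $f$, or $-\infty$ if there is none. The {\em $f$-list} of $y$ arranges all the sets containing $y$ by increasing $v_f$, with ties broken by index. It depends only on $f$. Let $Z_f(y)$ consist of its first $z$ sets.

Fix an enumeration of the elements. A fingerprint $f$ and a multiset of $q$ elements define a family of sets as follows. Go through the multiset in the order of the enumeration. For each occurrence of an element $y$, add the first $w$ sets of its $f$-list that have not been added yet. If there are always enough sets, we obtain a family of $qw$ sets, which we call a {\em test family}.

\begin{lemma}\label{lem:sample}
There is a family $\T$ of at most $\mu$ sets that contains at least $pqw/2$ members of every test family.
\end{lemma}

\begin{proof}
There are at most $\binom{n+q}{q}=2^{O(q\log\lambda)}$ multisets, and hence $2^{O(n\lambda^{-21})}$ test families. Put each set in $\T$ independently with probability $p$. By F3, a given test family is a counterexample with probability at most $e^{-pN/8}=e^{-n\lambda^{-20}/8}$. For large $\lambda$, the union bound is below $1/2$. Also, $|\T|\le\mu$ with probability at least $1/2$.
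\end{proof}

\subsubsection{Computing the Maxima}

Fix $\T$ as in Lemma~\ref{lem:sample}, and proceed as follows:
\begin{enumerate}
\item Set $u(y)=+\infty$ for every element that lies in fewer than $t$ members of $\T$. Let $Y$ consist of the other elements.
\item While $|Y|>n/\lambda$, perform a sweep on $Y$ and $\T$ with parameters $t,g$, using $\Z=\{Z_f: f\in\F\}$ in Lemma~\ref{lem:sweep}. Remove the certified elements from $Y$, and keep their bounds. At the end, set $u(y)=y$ for the elements left in $Y$.
\item Order all pairs of finite bounds within distance 3. This sorts the bounds $u(y)$, $y\in S$, for every set $S$.
\item In each $S$, keep the $h$ elements with the largest bounds (all elements, if $|S|\le h$). Let $\beta(S)$ be the largest bound of an element not kept, or $-\infty$ if there is none. Let $S'$ consist of the kept elements, together with $\beta(S)$ if it is an element of $S$.
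\item Call an element {\em popular} if it lies in more than $\lambda^{80}$ of the sets $S'$. Order all popular pairs within distance 1. Recursively find the maxima of the sets $S'$ with their popular elements removed. One more comparison per set gives $\max S'$.
\item If $\max S'\ge\beta(S)$, report $\max S'$ as the maximum of $S$. Otherwise, $S$ {\em fails}. Solve all failed sets together by Theorem~\ref{thm:few}.
\end{enumerate}
In Step 2, Lemma~\ref{lem:sweep} applies because $c_0g\mu L^3\le2c_0n/\lambda^2\le n/\lambda$. Each sweep removes a fraction $1/16$ of $Y$, so there are at most $\lambda$ sweeps.

\subsection{Analysis}

\subsubsection{Correctness}

Every $y\in S\setminus S'$ satisfies $y\le u(y)\le\beta(S)$. Hence the answers reported in Step 6 are correct. The real task is to show that few sets fail.

Fix the input order. Pick each element with probability $\lambda/k$. Then, for every set of size at least $k$ none of whose $k$ largest elements was picked, add one of them. The expected number of chosen elements is at most $n\lambda/k+me^{-\lambda}\le2n\lambda/k$. Hence there is a true fingerprint $f\in\F$ such that
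\begin{equation}\label{eq:net}
\text{every set $S$ has fewer than $k$ elements above $v_f(S)$.}
\end{equation}
Write $v=v_f$, and note that $v(S)\le\max S$. Call $T\in\T$ {\em inflated} if its final leader exceeds $v(T)$ in some sweep. Let $\C$ be the family of inflated sets.

\begin{lemma}\label{lem:inflated}
$|\C|\le pN/8$.
\end{lemma}

\begin{proof}
Say that $y\in S$ is {\em high} in $S$ if $y>v(S)$. By \eqref{eq:net}, there are at most $mk\le n\lambda^{24}$ such pairs. So at most $n\lambda^{24}/z=pn$ elements are high in more than $z$ sets. The sets in which $y$ is high form a prefix of its $f$-list. For every other $y$, they therefore belong to $Z_f(y)$.

By Lemma~\ref{lem:sweep}(ii), the number of elements that join a set in which they are high is, in one sweep, at most
\[
pn+O\big(nz/t+\mu L^3+n\lambda^{-21}\big)=O(p\lambda^4n).
\]
A set becomes inflated only if at least $g$ such elements join it. Summing over the sweeps gives $|\C|\le\lambda\cdot O(p\lambda^4n)/g=O(pN/\lambda)$, which is at most $pN/8$ for large $\lambda$.
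\end{proof}

Call $y\in S$ {\em alive} in $S$ if $u(y)>\max S$.

\begin{lemma}\label{lem:alive}
At most $3N$ sets have more than $h$ alive elements.
\end{lemma}

\begin{proof}
The elements left in $Y$ after Step 2 are never alive, so consider only the other elements $y$. Call $S\ni y$ {\em low} for $y$ if $v(S)<u(y)$. The low sets form a prefix of the $f$-list of $y$, and they include every set in which $y$ is alive.

Fewer than $t$ members of $\T\setminus\C$ are low for $y$. If $u(y)=+\infty$, this holds by Step 1. Otherwise $y$ was certified in some sweep, and in that sweep every such member $T$ has $r_B(T)\le v(T)<u(y)$.

We build a family $\E$, starting from the empty one. Go through these elements $y$ in the order of the enumeration. As long as at least $w$ sets outside $\E$ are low for $y$, add the first $w$ of them to $\E$ as a {\em packet}. Each packet has fewer than $t$ members of $\T\setminus\C$.

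Suppose $q$ packets were added. The first $q$ packets then form a test family. By Lemma~\ref{lem:inflated}, the number of its members in $\T$ is at most
\[
qt+|\C|\le pqw/8+pN/8<pqw/2,
\]
which contradicts Lemma~\ref{lem:sample}. Therefore $|\E|<qw\le2N$.

When the process ends, every element is alive in fewer than $w$ sets outside $\E$. So at most $nw/h=N$ sets outside $\E$ have more than $h$ alive elements.
\end{proof}

Suppose $S$ has at most $h$ alive elements. All of them are kept in Step 4, so $\beta(S)\le\max S$. If $y^*=\max S$ is not kept, then $y^*\le u(y^*)\le\beta(S)\le y^*$, and so $y^*=\beta(S)$. In either case $y^*\in S'$, and $S$ does not fail. By Lemma~\ref{lem:alive}, at most $3N$ sets fail.

\subsubsection{Bounding the Cost}

We first bound the cost outside the recursive call.
\begin{itemize}
\item[$-$] The sweeps cost $O(n)$ in total, since $|Y|$ decreases geometrically.
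\item[$-$] There are at most $\lambda\mu B+n/\lambda=O(n/\lambda)$ distinct finite bounds, so Step 3 costs $O(n)$.
\item[$-$] There are at most $m(h+1)/\lambda^{80}\le n/\lambda$ popular elements, so ordering them costs $O(n)$.
\item[$-$] Steps 5 and 6 each ask for at most $m$ comparisons that can be listed in advance. We answer each list by Theorem~\ref{thm:ls}, at cost $O(n\log D)$.
\item[$-$] The failed sets cost $O(n+NL^4)=O(n)$ by Theorem~\ref{thm:few}.
\end{itemize}
One level of the recursion thus costs $O(n\log D)$.

The recursive call has set sizes and degrees at most $\lambda^{80}$. As long as $L>\lceil D\rceil$, each level replaces $L$ by at most $80\log L+1$. Once $L\le\lceil D\rceil$, the next call is a base case. Initially $L\le\log(Dn)+1$. So there are $O(\log^*n)$ levels in general, and $O_c(1)$ levels if $D\ge\log^{(c)}n$.

\begin{theorem}\label{thm:sm}
The maxima of $m$ sets on $n\ge2$ elements can be found deterministically with $O(n\log(2+m/n)\cdot\log^*n)$ comparisons. If $m\ge n\log^{(c)}n$ for a constant $c$, then $O(n\log(2+m/n))$ comparisons suffice.
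\end{theorem}

\noindent{\bf Remark 1 (The Remaining Gap).} For $m=n$, every level of the recursion may examine a constant fraction of the elements. We do not know whether the resulting factor $\log^*n$ is necessary.

\runin{Remark 2 (Running Time).} The samples and tickets can be found by exhaustive search, so the comparison trees are computable from the graph or set system. We make no claim that they can be constructed in polynomial time.

\section{Matching Lower Bounds}

For completeness, we recall why the bounds claimed to be optimal cannot be improved; see also \cite{gkks}.

Let $n\le m\le\binom n2$ and $k=\lfloor m/n\rfloor+1$. The disjoint union of $\lfloor n/k\rfloor$ cliques of size $k$ has at most $m$ edges, and has $(k!)^{\lfloor n/k\rfloor}$ possible orientations. Local sorting therefore requires $\Omega(n\log(2+m/n))$ comparisons. Viewing edges as sets of size two gives the same bound for set maxima.

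For smaller $m$, a single set containing all the elements already requires $n-1$ comparisons. Thus Theorem~\ref{thm:ls} is tight for $n\le m\le\binom n2$, Theorem~\ref{thm:few} is tight for $m\le n/\log^4n$, and Theorem~\ref{thm:sm} is tight for $n\log^{(c)}n\le m\le\binom n2$.

\appendix
\section*{Appendix}

\section{Proof of Lemma~\ref{lem:rich}}\label{app:rich}

Let $\U$ be a family of at least $M/2$ blocks. At least $M/4$ of them are represented. Define an {\em incidence} as a pair $(x,S)$ in which $S\in\U$ is represented and $x\in S$ lies in the core of $S$. The core of a represented block contains at least $K/5$ of its elements. So there are at least $MK/20=nd/20$ incidences.

Let $d_x$ be the number of incidences at the vertex $x$. The vertices with $d_x<d/40$ account for at most $nd/40$ incidences. The remaining vertices account for at least $MK/40$.

Fix $x$ with $d_x\ge d/40$. Arrange its $d_x$ blocks by the number of vertices of $G$ that lie in their hulls, from fewest to most. Any two of these blocks share $x$, and their cores meet at $x$. Moreover, the hull of a later block cannot lie in the interior of the hull of an earlier one. Each block therefore covers itself and all later blocks. In particular, each of the first $\lceil d_x/2\rceil$ blocks covers at least $d_x/2\ge d/80$ members of $\U$, and hence at least $q$ of them.

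It follows that at least $MK/80$ incidences involve a block that covers at least $q$ members of $\U$. A block takes part in at most $K$ incidences, so there are at least $M/80$ such blocks. \qed

\end{document}
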